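\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sph}{\mathbb S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
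\newcommand{\bW}{\mathbf W}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\Proof}{\noindent{\bf Proof: }}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Spin waves at positive temperature]{Stiffness, spin waves and second sound at positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the linearized spin wave hydrodynamics of Halperin and Hohenberg from a microscopic dynamics at fixed positive temperature. The dynamics is that of $O(n)$ rotators on $\Z^d$, perturbed by random exchanges of momenta which conserve energy and angular momentum and whose rate may tend to zero. We show that on the Euler scale the equilibrium fluctuations of the angular momentum converge to a Gaussian solution of an undamped wave equation. Its coefficients are given by a static quantity, the stiffness of the Gibbs state. For $d\ge3$, at least $n-1$ waves have positive speed throughout the ordered phase. For plane rotators in $d=2$ the speed is positive throughout the Kosterlitz--Thouless phase. The proof homogenizes the Witten Laplacian using only its non-negativity, and needs no convexity, spectral gap or rate of mixing. The same tool gives a diffusive scaling limit for the transverse response function of the Langevin dynamics.
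\end{abstract}

\maketitle

\section{Introduction and outline}

A system with a broken continuous symmetry has more slow variables than conservation laws. Halperin and Hohenberg \cite{HH} argued that in a magnet the gradient of the order parameter pairs with the conserved generator of the symmetry to form a propagating wave, the analogue of second sound in a superfluid. They predicted that, at every temperature of the ordered phase, this wave is undamped to leading order in the wave number. Its speed $c$ should satisfy
$$
c^2=\rho_s/\chi\,,
$$
where $\rho_s$ is the stiffness and $\chi$ the susceptibility of the conserved quantity. At zero temperature this follows by linearizing the equations of motion. At positive temperature the spins fluctuate by order one, vortices have positive density, and the problem is to explain why the gradient of the phase behaves as if it were conserved.

To our knowledge the prediction has not been derived at a fixed positive temperature for any short range system of compact spins. Olla, Varadhan and Yau \cite{OVY} obtained the Euler equations for a Hamiltonian system with a weak conservative noise, in a region free of phase transitions. For anharmonic chains with such a noise, the Euler limit and its equilibrium fluctuations are due to Braxmeier-Even and Olla \cite{BO} and to Olla and Xu \cite{OX}. Sound there comes from the exact conservation of the stretch, which rotators lack (see \cite{Sp}). Doyon's projection theorem \cite{Do} needs no noise, but it assumes clustering and leaves the space of conserved quantities undetermined. Massless equilibrium states are treated in \cite{NS,GOS} for real valued fields with a convex interaction, and a macroscopic equation for Heisenberg spins is obtained in \cite{GKMMN} as the temperature tends to zero.

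We prove the prediction for $O(n)$ rotators whose momenta are randomly exchanged between neighbors. As in \cite{OVY}, the noise respects the conservation laws, may have vanishing strength, and does not appear in the limit. The stiffness is defined in Definition \ref{def:stiff} through the free energy cost of twisting the boundary condition, and Proposition \ref{prop:stiff} shows that it exists. Our main result, Theorem \ref{thm:main}, gives the wave equation with exactly this coefficient. By Corollary \ref{cor:main} the speed is positive in the whole ordered phase when $d\ge3$, and in the whole Kosterlitz--Thouless phase when $d=n=2$.

The main step is to split the current of angular momentum into a slow part and a part which averages out in time. We construct the slow part in Section \ref{sec:witten} from the resolvent of an auxiliary Langevin dynamics. Its gradient is governed by the Witten Laplacian, as in the work of Helffer and Sj\"ostrand \cite{HeS} and of Naddaf and Spencer \cite{NS}. These authors rely on convexity. Proposition \ref{prop:abs} shows that non-negativity of the Witten Laplacian, which always holds, suffices for homogenization. We cannot describe the kernel on which the homogenized operator acts, but we do not need to, because the exchanges of momenta retain only the average of a vector in this kernel. Section \ref{sec:stiff} identifies this average with the stiffness, Section \ref{sec:dyn} proves the main theorem, and Section \ref{sec:phases} treats the low temperature phases. In Section \ref{sec:lang} we deduce that the transverse response of the Langevin dynamics has dynamic exponent $2$.

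Our results concern fluctuations and linear response around equilibrium, and do not cover the dynamics without noise. For $n\ge3$ we do not prove that the stiffness is isotropic, nor that it vanishes for the unbroken generators. For the Langevin dynamics we do not prove that the limiting response is a single exponential.

\section{The setting: spin waves at equilibrium}\label{sec:setting}

Fix $d\ge1$, $n\ge2$ and $\beta>0$. Let $\Sph$ be the unit sphere of $\R^n$. Let $\fg$ be the space of antisymmetric $n\times n$ matrices with inner product $\la a,a'\ra=-\frac12{\rm tr}(aa')$, so that $|av|\le|a||v|$. For $u,v\in\R^n$ put $u\wedge v=vu^T-uv^T\in\fg$. Then $\la a,u\wedge v\ra=v\cdot au$. Each $x\in\Z^d$ carries a spin $S_x\in\Sph$ and an angular momentum $p_x\in\fg$, which evolve by
\begin{equation}\label{eq:ode}
\dot S_x=p_xS_x\,,\qquad \dot p_x=\sum_{y\sim x}S_x\wedge S_y\,.
\end{equation}
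For $n=2$ these are the equations $\ddot\theta_x=\sum_{y\sim x}\sin(\theta_y-\theta_x)$ of coupled plane rotators. For $n\ge3$ they are a lattice form of the reversible equations of \cite{HH,SSS}, with $\chi=1$.

In addition, each pair of neighbors exchanges its momenta at rate $\gamma$, independently of the others (compare \cite{BBO}). Both mechanisms formally conserve $\sum_xp_x$ and the energy $\frac12\sum_x|p_x|^2-\sum_{\{x,y\}}S_x\cdot S_y$, where $\{x,y\}$ runs over the edges. The infinite volume process is constructed in Lemma \ref{lem:dyn}.

We write $U=-\beta\sum_{\{x,y\}}S_x\cdot S_y$, denote the shifts by $\tau_xF(S)=F(S_{x+\cdot})$, and denote the unit vectors of $\Z^d$ by $e_1,\ldots,e_d$.

\begin{assumption}\label{ass}
The measure $\mu$ is a Gibbs measure for $U$ which is translation invariant, ergodic, and invariant under the inversion $\iota:(S_x)\mapsto(S_{-x})$. The process starts from the stationary law $\PP$ under which $S$ has law $\mu$ and the $p_x$ are independent of $S$, i.i.d., centered Gaussian with covariance $\beta^{-1}{\rm Id}$. The rate $\gamma=\gamma_\eps$ depends on the scaling parameter $\eps\downarrow0$ in such a way that $\gamma/\eps\to\infty$ and $\eps\gamma\to0$.
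\end{assumption}

This assumption is in force throughout. We write $m=\E S_0\in\R^n$ for the magnetization.

\begin{definition}\label{def:stiff}
Let $k\in\R^d$, $a\in\fg$ and $\Lambda_\ell=\{1,\ldots,\ell\}^d$. Let $\mathcal Z_\ell(S,s)$ be the partition function of $U$ in $\Lambda_\ell$ with the twisted boundary condition $(e^{s(k\cdot y)a}S_y)_{y\notin\Lambda_\ell}$. The {\em stiffness} of $\mu$ is given by
\begin{equation}\label{eq:stiff}
\la a,\Upsilon(k)a\ra=-\lim_{\ell\to\infty}\frac1{\beta\ell^d}\,\E\Big[\partial_s^2\log\mathcal Z_\ell(S,s)\big|_{s=0}\Big].
\end{equation}
\end{definition}

This is the helicity modulus of \cite{FBJ}, with boundary conditions drawn from $\mu$ itself. We say that $\mu$ obeys the {\em infrared bound} if, for all finitely supported $g:\Z^d\to\R^n$,
\begin{equation}\label{eq:IR}
\E\Big(\sum_x(\Delta g)_x\cdot S_x\Big)^2\le\frac1\beta\sum_{\{x,y\}}|g_x-g_y|^2,
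\end{equation}
where $\Delta$ is the lattice Laplacian.

\begin{proposition}\label{prop:stiff}
The limit \eqref{eq:stiff} exists. It defines a symmetric operator $\Upsilon(k)$ on $\fg$ whose entries are quadratic forms in $k$, and
\begin{equation}\label{eq:upper}
0\le\la a,\Upsilon(k)a\ra\le\sum_ik_i^2\,\E[aS_0\cdot aS_{e_i}]\le|k|^2|a|^2.
\end{equation}
If $\mu$ obeys the infrared bound, then also $\la a,\Upsilon(k)a\ra\ge|k|^2|am|^2$.
\end{proposition}

We let $\Upsilon$ act on $L^2(\R^d;\fg)$ as a Fourier multiplier. For a Schwartz function $f$ put $f^\eps_x=\eps^{d/2}f(\eps x)$, and for $\fg$-valued $f$ define
$$
Y_t^\eps(f)=\sum_x\la f^\eps_x,p_x(t/\eps)\ra\,.
$$

\begin{theorem}[Spin waves]\label{thm:main}
As $\eps\downarrow0$, the finite dimensional distributions and the covariances of $Y^\eps_t(f)$ converge to those of the centered Gaussian process with
\begin{equation}\label{eq:cov}
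\E[Y_t(f)Y_s(g)]=\beta^{-1}\big\la f,\cos\big((t-s)\sqrt\Upsilon\,\big)g\big\ra_{L^2}\,.
\end{equation}
In particular $\partial_t^2Y=-\Upsilon Y$. Moreover, for any $\R^n$-valued Schwartz function $\varphi$,
\begin{equation}\label{eq:jos}
\eps\sum_x\varphi^\eps_x\cdot\big(S_x(t/\eps)-S_x(0)\big)-\int_0^tY^\eps_s(m\wedge\varphi)\,ds\to0\quad\mbox{in }L^2.
\end{equation}
\end{theorem}

\begin{remark}
{\rm Suppose the initial momenta are shifted by $g^\eps_x$. The new law has density proportional to $e^{\beta Y_0^\eps(g)}$, which is bounded in every $L^q$. Hence the mean of $Y^\eps_t(f)$ converges to $\la f,\cos(t\sqrt\Upsilon)g\ra$, so the response solves the same wave equation as the fluctuations.}
\end{remark}

Let $\bar\mu$ be a limit point of the Gibbs measures on tori in a constant external field, as first the volume tends to infinity and then the field tends to zero. We say that $\beta$ is in the {\em ordered phase} if $\bar\mu(S_0)\ne0$. For $d\ge3$ this holds for all large $\beta$ \cite{FSS}.

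\begin{corollary}\label{cor:main}
{\rm(a)} Let $d\ge3$ and let $\beta$ be in the ordered phase. Almost every ergodic component $\mu$ of $\bar\mu$ satisfies Assumption \ref{ass} and the infrared bound, and those with $m\ne0$ have positive measure. For such $\mu$, at least $n-1$ eigenvalues of $\sqrt{\Upsilon(k)}$ lie in $[\,|m||k|,|k|\,]$.

{\rm(b)} If in addition $n=2$, then $\mu=\bar\mu$ and $\partial_t^2Y=\rho_s\Delta Y$ with $|m|^2\le\rho_s\le\E[S_0\cdot S_{e_1}]$.

{\rm(c)} Let $d=n=2$ and let $\mu$ be the translation invariant Gibbs measure. Then $\partial_t^2Y=\rho_s\Delta Y$. There is a universal $c>0$ such that $\beta\rho_s\ge c$ whenever $\E[S_0\cdot S_x]$ does not decay exponentially.
\end{corollary}

The hypothesis of (c) defines the Kosterlitz--Thouless phase, and it holds for all large $\beta$ \cite{FS}. In this phase the wave propagates although $m=0$.

\section{General theory: homogenization without convexity}\label{sec:witten}

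This section involves only the spins. Hilbert spaces are complex, and inner products are antilinear in the first argument. For a non-negative operator $T$ we write $T[v]=\|T^{1/2}v\|^2$.

\medskip\noindent{\bf The Witten Laplacian.}
Let $\cG$ be the space of smooth functions of finitely many spins. Let $\cH$ be the space of vector fields $\xi=(\xi_x)$, with $\xi_x(S)$ tangent to $\Sph$ at $S_x$ and $\|\xi\|^2=\sum_x\E|\xi_x|^2<\infty$. We call $\xi$ {\em local} if it has finitely many non-zero components, each a smooth function of finitely many spins. For local $\xi$ put
$$
\nabla^*\xi=\sum_x(\xi_x\cdot\nabla_xU-{\rm div}_x\,\xi_x)\,.
$$
The DLR equations give $\la\nabla^*\xi,F\ra=\la\xi,\nabla F\ra$ for $F\in\cG$, so $\nabla$ is closable. The generator $\cL=-\nabla^*\nabla$ of the Langevin dynamics is essentially self-adjoint on $\cG$ in $L^2(\mu)$, for any Gibbs measure $\mu$ (see \cite{HoS,AKR}). We keep the notation $\nabla,\cL$ for the closures. For local $\xi$ let
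$$
Q(\xi)=\sum_{x,y}\E|\nabla_y\xi_x|^2+\sum_{x,y}\E[\bar\xi_x\cdot W_{xy}\xi_y]\,,\qquad W_{xy}=\nabla_x\nabla_yU+(n-2)1_{x=y}\,,
$$
where the derivatives are covariant. The matrices $W_{xy}$ are bounded, vanish for $|x-y|>1$, and have norm at most $\beta$ for $x\sim y$.

\begin{lemma}\label{lem:W}
The form $Q$ is closable and
\begin{equation}\label{eq:boch}
\|\nabla^*\xi\|^2\le Q(\xi)\,.
\end{equation}
Thus its operator $\bW$ is non-negative and $\nabla^*$ extends to $\cD(Q)$. If $F\in\cD(\cL)$, then $\nabla F\in\cD(Q)$ and $\nabla^*\nabla F=-\cL F$. For $\lambda>0$ and $F\in\cD(\nabla)$,
\begin{equation}\label{eq:inter}
\nabla(\lambda-\cL)^{-1}F=(\lambda+\bW)^{-1}\nabla F\,.
\end{equation}
\end{lemma}

\Proof The first sum in $Q$ is the form of a non-negative symmetric operator and the second is bounded, so $Q$ is closable. Condition on the spins outside a large box and apply the integrated Bochner formula on the resulting product of spheres. It gives
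$$
\|\nabla^*\xi\|^2=\sum_{x,y}\E\,{\rm tr}(\nabla_y\bar\xi_x\,\nabla_x\xi_y)+\sum_{x,y}\E[\bar\xi_x\cdot W_{xy}\xi_y]\,,
$$
and \eqref{eq:boch} follows from the Cauchy--Schwarz inequality.

Since Hessians are symmetric, polarization also yields $Q(\xi,\nabla F)=-\la\nabla^*\xi,\cL F\ra$ for $F\in\cG$. In particular $Q(\nabla F)=\|\cL F\|^2$. As $\cG$ is a core, these identities extend to $F\in\cD(\cL)$. Hence for $F'=(\lambda-\cL)^{-1}F$ and local $\xi$,
$$
\lambda\la\xi,\nabla F'\ra+Q(\xi,\nabla F')=\la\nabla^*\xi,F\ra=\la\xi,\nabla F\ra\,,
$$
which is \eqref{eq:inter}. \qed

\medskip
Let $\fh\subset\cH$ consist of the fields whose only component is at the origin. From now on $dk$ denotes Lebesgue measure divided by $(2\pi)^d$. The map
$$
\xi\mapsto\wh\xi(k)=\sum_xe^{-ik\cdot x}\tau_{-x}\xi_x
$$
is unitary from $\cH$ onto $L^2([-\pi,\pi]^d;\fh)$. It turns $\bW$ into multiplication by the operators $T(k)$ on $\fh$ given by
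\begin{equation}\label{eq:Tk}
T(k)[v]=\sum_y\E|\nabla_yv|^2+\sum_{|z|\le1}e^{ik\cdot z}\,\E[\bar v\cdot W_{0z}\tau_zv]\,.
\end{equation}
Their common form domain has the local $v$ as a core. Only two properties of $T(k)$ matter. First, $T(k)-T(0)$ is a trigonometric polynomial with bounded coefficients. Second, $T(k)\ge0$ for every $k$, by \eqref{eq:boch} and continuity in $k$.

For $F\in\cG$ let $\omega_F(k)$ denote the transform of $\nabla F$. The transform of $\nabla\sum_xb_x\tau_xF$ is then $\wh b(k)\omega_F(k)$.

\medskip\noindent{\bf Perturbation of a non-negative operator.}
The operator $A$ below is analogous to the spectral germ of Birman and Suslina \cite{BS}. Here, however, zero need not be isolated in the spectrum, and the kernel may be infinite dimensional.

\begin{proposition}\label{prop:abs}
Let $T$ be self-adjoint, with kernel $\cK$ and orthogonal projection $\Pi$ on $\cK$. Suppose that $T_\eps=T+\eps B+\eps^2C+O(\eps^3)$ is non-negative for all small real $\eps$, where $B$, $C$ and the error term are bounded and self-adjoint. Then there is a bounded $D:\cK\to\cK^\perp$ with $\la v,B\phi\ra=\la T^{1/2}v,D\phi\ra$ for all $v\in\cD(T^{1/2})$, and the operator $A=\Pi C\Pi-D^*D$ on $\cK$ satisfies $0\le A\le\|C\|$.

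Suppose further that $g_\eps=\eps^{-1}g_0+g_1+o(1)$ as $\eps\downarrow0$, where $|\la v,g_0\ra|^2\le cT[v]$ for all $v$. Define $h\in\cK^\perp$ by $\la v,g_0\ra=\la T^{1/2}v,h\ra$, and set
$$
\wt g=\Pi g_1-D^*h\,,\qquad u_\eps=(\lambda+\eps^{-2}T_\eps)^{-1}g_\eps\,.
$$
Then for $\lambda>0$ and $v\in\cD(T^{1/2})$, as $\eps\downarrow0$,
\begin{align}
&u_\eps\to(\lambda+A)^{-1}\wt g\quad\mbox{in norm},\label{eq:a1}\\
&\la g_\eps,u_\eps\ra\to\|h\|^2+\la\wt g,(\lambda+A)^{-1}\wt g\ra\,,\label{eq:a2}\\
&\limsup\eps^{-2}T_\eps[u_\eps-\eps v]\le\|h-T^{1/2}v\|^2+\lambda^{-1}\|\wt g\|^2.\label{eq:a3}
\end{align}
\end{proposition}

\Proof For $\phi\in\cK$,
$$
0\le T_\eps[\phi+\eps v]=\eps\la\phi,B\phi\ra+\eps^2\big(T[v]+2\re\la v,B\phi\ra+\la\phi,C\phi\ra\big)+O(\eps^3)\,.
$$
Since $\eps$ may have either sign, the linear term vanishes and the bracket is non-negative. Thus $|\la v,B\phi\ra|^2\le T[v]\la\phi,C\phi\ra$. The Riesz theorem provides $D\phi$ with $\|D\phi\|^2\le\la\phi,C\phi\ra$, which proves the first assertion.

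From $0\le T_{2\eps}=2T_\eps-T+O(\eps^2)$ we obtain
\begin{equation}\label{eq:coer}
T\le2T_\eps+c'\eps^2.
\end{equation}
This inequality takes the place of ellipticity. Put $w_\eps=\eps^{-1}T^{1/2}u_\eps$. Then
\begin{equation}\label{eq:en}
\lambda\|u_\eps\|^2+\eps^{-2}T_\eps[u_\eps]=\la u_\eps,g_\eps\ra=\la w_\eps,h\ra+\la u_\eps,g_1+o(1)\ra\,,
\end{equation}
so by \eqref{eq:coer} both $u_\eps$ and $w_\eps$ are bounded. Let $(u,w)$ be a weak limit point. Then $w\in\cK^\perp$, and $u\in\cK$ because $T^{1/2}u_\eps\to0$.

Testing the equation for $u_\eps$ against $\eps v$ gives in the limit
$$
\la T^{1/2}v,w\ra+\la v,Bu\ra=\la v,g_0\ra\,,
$$
that is, $w=h-Du$. Now test it against $\phi\in\cK$, using $\la\phi,g_0\ra=0$ and $\eps^{-1}\la B\phi,u_\eps\ra=\la D\phi,w_\eps\ra$. This gives
$$
\lambda\la\phi,u\ra+\la D\phi,w\ra+\la\phi,Cu\ra=\la\phi,g_1\ra\,.
$$
Hence $(\lambda+A)u=\wt g$. This identifies the weak limit, and \eqref{eq:a2} follows from \eqref{eq:en}.

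Both sides of \eqref{eq:a2} are convex and differentiable in $\lambda$, so their derivatives converge too. This says that $\|u_\eps\|\to\|u\|$, which proves \eqref{eq:a1}. Finally, by the equation for $u_\eps$,
$$
\eps^{-2}T_\eps[u_\eps-\eps v]\le\la u_\eps,g_\eps\ra-2\re\la v,\eps g_\eps-\eps\lambda u_\eps\ra+T_\eps[v]\,,
$$
and \eqref{eq:a3} follows from \eqref{eq:a2}. \qed

\medskip\noindent{\bf The slow part of the current.}
Maps that are linear on $\fg$ are extended to its complexification. Let $X:\fg\to\fh$ be the infinitesimal rotation $Xa=aS_0$. Its adjoint is $X^*v=\E[S_0\wedge v]$. With $j_i^a=S_{e_i}\cdot aS_0$ we have
\begin{equation}\label{eq:G}
G^a:=\nabla^*Xa=-\beta\sum_{y\sim0}S_y\cdot aS_0=-\beta\sum_i(j_i^a-\tau_{-e_i}j_i^a)\,.
\end{equation}
For real $a$ and $b$, the function $\sum_xb_x\tau_xG^a$ is the derivative of $U$ along the rotations $S_x\mapsto e^{sb_xa}S_x$. Integrating by parts, its mean square equals the mean of the second derivative of $U$. Thus
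\begin{equation}\label{eq:ward}
\Big\|\sum_xb_x\tau_xG^a\Big\|^2=\beta\sum_{x,i}|b_{x+e_i}-b_x|^2\,\E[aS_0\cdot aS_{e_i}]\,,
\end{equation}
and this extends to complex $b$.

Fix $k\in\R^d$ and $a\in\fg$. We apply Proposition \ref{prop:abs} with
$$
T_\eps=T(\eps k)\,,\qquad g_\eps=\eps^{-2}\omega_{G^a}(\eps k)\,.
$$
By \eqref{eq:G}, $\omega_{G^a}(k)=-\beta\sum_i(1-e^{ik_i})\omega_{j^a_i}(k)$. So $g_\eps$ has the required expansion, with
\begin{equation}\label{eq:g0}
g_0=i\nabla_0I\,,\qquad I=\beta\sum_{x,i}k_i\tau_xj^a_i\,,
\end{equation}
where only finitely many terms of the formal sum $I$ depend on $S_0$.

To check the hypothesis on $g_0$, pair $\nabla^*(b_x\tau_xv)_x$ with $\sum_xb_x\tau_xG^a$, use \eqref{eq:boch} and \eqref{eq:ward}, and let $|\wh b|^2$ concentrate at $\eps k$. This gives
\begin{equation}\label{eq:gb}
|\la v,g_\eps\ra|^2\le\beta|k|^2|a|^2\,\eps^{-2}T_\eps[v]\,.
\end{equation}
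Multiplying by $\eps^2$ and letting $\eps\downarrow0$ verifies the hypothesis. By \eqref{eq:en} and \eqref{eq:gb}, also
$$
\lambda\|u_\eps\|^2+\eps^{-2}T_\eps[u_\eps]\le\beta|k|^2|a|^2.
$$
This justifies dominated convergence in $k$ whenever it is used below.

We regard $g_\eps(k)$, $u_\eps(k)$, $h(k)$ and $\wt g(k)$ as linear maps from $\fg$ to $\fh$. By their definitions, $h(k)$ is linear in $k$ and $\wt g(k)$ is a homogeneous quadratic polynomial in $k$.

Fix $K<\infty$. Let $\cT_K$ be the space of Schwartz functions whose Fourier transform is supported in the ball $B_K$, and take $\eps<\pi/K$. For $v\in L^2(B_K;\fh)$, let $[v]_\eps\in\cH$ be the field whose transform at $\eps k$ is $\eps^{-d/2}v(k)$. The map $v\mapsto[v]_\eps$ is an isometry. By Poisson summation, for scalar $f\in\cT_K$ and $v\in\fh$, the field $[\wh fv]_\eps$ has components $f^\eps_x\tau_xv$. For $\fg$-valued $f\in\cT_K$ we define the current and its slow part by
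$$
J(f)=-\frac1{\beta\eps}\nabla^*[X\wh f\,]_\eps\,,\qquad Z(f)=\lambda(\lambda-\eps^{-2}\cL)^{-1}J(f)\,.
$$
By \eqref{eq:ward}, uniformly in $\eps$ and $\lambda$,
\begin{equation}\label{eq:ZJ}
\|Z(f)\|^2\le\la J(f),Z(f)\ra\le\|J(f)\|^2\le c_K\|f\|^2.
\end{equation}
We write $F\simeq F'$ if $\lim_{\lambda\to\infty}\limsup_{\eps\downarrow0}\|F-F'\|=0$. We call $v\in\fh$ {\em odd} if $v\circ\iota=-v$.

\begin{lemma}\label{lem:split}
For $\fg$-valued $f\in\cT_K$,
\begin{equation}\label{eq:gradZ}
\eps^{-1}\nabla Z(f)\simeq-\beta^{-1}[\wt g\wh f\,]_\eps\,.
\end{equation}
Further, for each $\delta>0$ there are linear maps $v_1,\ldots,v_d$ from $\fg$ to the odd local elements of $\fh$ such that, with $v(k)=\sum_ik_iv_i$,
\begin{equation}\label{eq:fast}
\limsup_{\lambda\to\infty}\limsup_{\eps\downarrow0}\big\|J(f)-Z(f)+\beta^{-1}\nabla^*[v\wh f\,]_\eps\big\|\le\delta\,.
\end{equation}
\end{lemma}

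\Proof We have $\nabla J(f)=-\eps\beta^{-1}[g_\eps\wh f\,]_\eps$. Hence, by Lemma \ref{lem:W},
\begin{equation}\label{eq:two}
\eps^{-1}\nabla Z(f)=-\beta^{-1}[\lambda u_\eps\wh f\,]_\eps\,,\qquad J(f)-Z(f)=-\frac1{\beta\eps}\nabla^*[u_\eps\wh f\,]_\eps\,.
\end{equation}
The first identity and \eqref{eq:a1} give \eqref{eq:gradZ}. By the second identity, \eqref{eq:boch} and \eqref{eq:a3}, the square of the left side of \eqref{eq:fast} is at most
$$
\beta^{-2}\int\big\|\big(h(k)-T(0)^{1/2}v(k)\big)\wh f(k)\big\|^2dk\,.
$$
This can be made arbitrarily small, because $h(k)\in\cK^\perp$ is linear in $k$ and the local fields are a form core. The inversion acts unitarily on $\fh$ and commutes with $T(0)$, while $g_0$ is odd by \eqref{eq:g0}. Thus $h$ is odd, and we may replace each $v_i$ by its odd part. \qed

\section{The corresponding stiffness}\label{sec:stiff}

We prove Proposition \ref{prop:stiff} together with the formula
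\begin{equation}\label{eq:ident}
\Upsilon(k)=M(k):=\beta^{-1}X^*\wt g(k)\,.
\end{equation}
Both sides will be compared with the same variational problem.

For local $v\in\fh$ let $N(v)=\sum_z\la\nabla^*v,\tau_z\nabla^*v\ra$. Only finitely many terms are non-zero, since each equals $\la v,\nabla\tau_z\nabla^*v\ra$. Thus $N$ is a non-negative quadratic form. With $I$ as in \eqref{eq:g0}, put
$$
\kappa(k)=\beta\sum_ik_i^2\,\E[aS_0\cdot aS_{e_i}]\,,\qquad\Psi_k(v)=\kappa(k)-2\re\la v,i\nabla_0I\ra+N(v)\,.
$$
Expanding the square and using \eqref{eq:ward} and \eqref{eq:g0}, we find for scalar $f\in\cT_K$ that
\begin{equation}\label{eq:Psi}
\lim_{\eps\downarrow0}\big\|\eps^{-1}\nabla^*[\wh f\,(Xa-\eps v)]_\eps\big\|^2=\int\Psi_k(v)|\wh f(k)|^2dk\,.
\end{equation}

\begin{lemma}\label{lem:var}
The matrix $M(k)$ is real, symmetric and non-negative. For $a\in\fg$,
\begin{equation}\label{eq:var}
\beta\la a,M(k)a\ra=\inf_{v\ {\rm local}}\Psi_k(v)=\kappa(k)-\sup_{v\ {\rm real,\ local}}\big\{2\E[v\cdot\nabla_0I]-N(v)\big\}.
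\end{equation}
\end{lemma}

\Proof All limits are taken first in $\eps$ and then in $\lambda$. By \eqref{eq:gradZ},
\begin{equation}\label{eq:JZ}
\beta^2\la J(f),Z(f)\ra=-\beta\big\la[X\wh f\,]_\eps,\eps^{-1}\nabla Z(f)\big\ra\to\beta\int\la\wh f,M\wh f\,\ra\,dk\,.
\end{equation}
The left side is non-negative for all complex $f$, so $M(k)$ is Hermitian and non-negative. Complex conjugation changes $k$ into $-k$ in the definition of $\wt g$, and $\wt g$ is even in $k$. Hence $M(k)$ is real.

Now let $f$ be scalar and write $J=J(fa)$, $Z=Z(fa)$. By \eqref{eq:ward}, $\beta^2\|J\|^2\to\int\kappa|\wh f|^2dk$. By \eqref{eq:two} and \eqref{eq:a2},
$$
\beta^2\la J,J-Z\ra=\int\la g_\eps a,u_\eps a\ra|\wh f|^2dk\to\int\|h(k)a\|^2|\wh f|^2dk\,.
$$
We compare with \eqref{eq:JZ}. Since $f$ and $K$ are arbitrary,
$$
\beta\la a,M(k)a\ra=\kappa(k)-\|h(k)a\|^2=\inf_{v\ {\rm local}}\big\{\kappa(k)-2\re\la v,g_0\ra+T(0)[v]\big\}.
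$$
By \eqref{eq:boch} we have $N(v)\le T(0)[v]$, so this is at least $\inf_v\Psi_k(v)$.

For the reverse inequality let $J'=J+\beta^{-1}\nabla^*[\wh fv]_\eps$. Since $\|\nabla Z\|=O(\eps)$, we have $\la J',Z\ra=\la J,Z\ra+O(\eps)$. Hence, by \eqref{eq:ZJ},
$$
\|J'\|^2\ge2\re\la J',Z\ra-\|Z\|^2\ge\la J,Z\ra-O(\eps)\,.
$$
Now \eqref{eq:Psi} and \eqref{eq:JZ} give $\Psi_k(v)\ge\beta\la a,M(k)a\ra$. The last expression in \eqref{eq:var} follows because $N(v)=N(\re v)+N({\rm Im}\,v)$. \qed

\medskip\noindent{\bf Proof of Proposition \ref{prop:stiff} and of \eqref{eq:ident}:}
Write $\Lambda=\Lambda_\ell$. Let $I_\Lambda$ be the part of $I$ coming from the edges that meet $\Lambda$, and put
$$
\phi=I_\Lambda-\E[I_\Lambda\,|\,S_{\Lambda^c}]\,,\qquad V_\ell=\E\phi^2.
$$
After the change of variables $S_x\mapsto e^{s(k\cdot x)a}S_x$ in $\Lambda$, the edge $\{x,x+e_i\}$ contributes $\beta S_x\cdot e^{sk_ia}S_{x+e_i}$ to the exponent in $\mathcal Z_\ell$. Differentiating twice,
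$$
-\E\big[\partial_s^2\log\mathcal Z_\ell(S,s)|_{s=0}\big]=\ell^d\kappa(k)-V_\ell+O(\ell^{d-1})\,.
$$
It therefore suffices to show that $\ell^{-d}V_\ell$ converges to the supremum $\Sigma$ in \eqref{eq:var}.

Given a real local $v$, let $\xi_x=1_{x\in\Lambda}\tau_xv$. Then $\E[\nabla^*\xi\,|\,S_{\Lambda^c}]=0$, so
$$
V_\ell\ge2\E[I_\Lambda\nabla^*\xi]-\E(\nabla^*\xi)^2=\ell^d\big(2\E[v\cdot\nabla_0I]-N(v)\big)+O(\ell^{d-1})\,.
$$
Thus $\liminf\ell^{-d}V_\ell\ge\Sigma$.

Conversely, solving the Poisson equation on the compact manifold $\Sph^\Lambda$, with the boundary spins as smooth parameters, we write $\phi=\nabla^*\xi$ for a real local field $\xi$ with components in $\Lambda$. Let $r=(\ell+1)^d$ and $v=r^{-1}\sum_{x\in\Lambda}\tau_{-x}\xi_x$. Then
$$
\E[v\cdot\nabla_0I]=\frac{V_\ell}r\,,\qquad N(v)=r^{-2}\lim_{L\to\infty}L^{-d}\Big\|\sum_{z\in\Lambda_L}\tau_z\phi\Big\|^2.
$$
The functions $\tau_z\phi$ with $z$ in one coset of $(\ell+1)\Z^d$ are orthogonal, and there are $r$ cosets. By the triangle inequality $N(v)\le V_\ell/r$. Hence $\Sigma\ge V_\ell/r$ for every $\ell$. This proves the existence of the limit and \eqref{eq:ident}. Taking $v=0$ in \eqref{eq:var} gives \eqref{eq:upper}.

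The lower bound is a form of Mermin's classical Bogoliubov inequality \cite{Me}. Take a unit vector $\nu\in\R^n$, a local $v\in\fh$ and a scalar $f\in\cT_K$, and let $F=\eps^{-1}\sum_x(\Delta f^\eps)_x\,\nu\cdot S_x$. By \eqref{eq:IR}, $\|F\|^2\le\beta^{-1}\int|k|^2|\wh f|^2dk$. Integrating by parts,
$$
\big\la\eps^{-1}\nabla^*[\wh f\,(Xa-\eps v)]_\eps,F\big\ra\to-(\nu\cdot am)\int|k|^2|\wh f|^2dk\,.
$$
The Cauchy--Schwarz inequality and \eqref{eq:Psi} now give $\Psi_k(v)\ge\beta|k|^2(\nu\cdot am)^2$. It remains to optimize over $v$ and $\nu$. \qed

\section{The dynamics on the Euler scale}\label{sec:dyn}

The generator is $\cA+\gamma\cS$. Here $\cA$ is the derivative along \eqref{eq:ode}, and $\cS w=\sum_{\{x,y\}}(w^{xy}-w)$, where $w^{xy}$ is $w$ with $p_x$ and $p_y$ exchanged. Let $\cE(w)=-\la w,\cS w\ra$, and write $w(t)$ for the value of $w$ at time $t$. The estimate in the next lemma is the forward--backward martingale argument of Lyons and Zheng \cite{LZ}.

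\begin{lemma}\label{lem:dyn}
The process exists as a limit of finite volume dynamics and is stationary under $\PP$. If $w$ is smooth, local and polynomial in $p$, then
\begin{equation}\label{eq:fb}
\Big\|w(t)-w(0)-\int_0^t\cA w(s)\,ds\Big\|^2+\gamma^2\Big\|\int_0^t\cS w(s)\,ds\Big\|^2=2\gamma t\,\cE(w)\,.
\end{equation}
\end{lemma}

\Proof For finite $\Lambda$, run \eqref{eq:ode} and the exchanges inside $\Lambda$ and freeze the other variables. The flow preserves volume and the energy in $\Lambda$, so $\PP$ is invariant by the DLR equations. The stationary process is also invariant under time reversal combined with $p\mapsto-p$.

Couple the processes in $\Lambda\subset\Lambda'$ through the same initial condition and clocks. Let $\delta_x(t)$ be the expectation of $|S_x-S'_x|+|p_x-p'_x|$ at time $t$, which is bounded by stationarity. Since $p_x$ is antisymmetric, $|S_x-S_x'|$ grows at rate at most $|p_x-p'_x|$. Hence, for $x$ in the interior of $\Lambda$,
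$$
\delta_x(t)\le c\int_0^t\max_{|y-x|\le1}\delta_y(s)\,ds\,.
$$
Iterating, $\delta_x(t)\le c(ct)^r/r!$ when $x$ is at distance more than $r$ from $\Lambda^c$. So local functions of polynomial growth converge in $L^2$ as $\Lambda\uparrow\Z^d$, locally uniformly in time. It therefore suffices to prove \eqref{eq:fb} in a large finite volume.

There $\Sigma_t=w(t)-w(0)-\int_0^t\cA w\,ds$ is the sum of the jumps of $w$. The martingale $\Sigma_t-\gamma\int_0^t\cS w\,ds$ has second moment $2\gamma t\cE(w)$. By time reversal, $-\Sigma_t-\gamma\int_0^t\cS w\,ds$ has the same second moment. Averaging the two identities gives \eqref{eq:fb}. \qed

\medskip
Fix an orthonormal basis $(a_\alpha)$ of $\fg$, write $p_x^\alpha$ for the coordinates of $p_x$, and fix $t_0<\infty$. We call $V=V^\eps\in L^2(\PP)$ {\em negligible} if
$$
\sup_{t\le t_0}\Big\|\int_0^tV(s/\eps)\,ds\Big\|\to0\quad\mbox{as }\eps\downarrow0\,.
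$$

\begin{lemma}\label{lem:avg}
Let $f$ be a scalar Schwartz function and $\psi\in\cG$. The following are negligible:

{\rm(a)} $V=\sum_xf^\eps_x\,q(p_x)\,\tau_x\psi$, where $q$ is a polynomial of degree at most two and $\E q(p_0)=\E\psi=0$;

{\rm(b)} $V=\sum_xf_x^\eps\,p^\alpha_xp^{\alpha'}_{x+z}\,\tau_x\psi$, where $z\ne0$.
\end{lemma}

\Proof The operator $\cS$ is bounded on the closure in $L^2(\PP)$ of the local polynomials of degree at most two in $p$. So the bound on $\int\cS w$ in \eqref{eq:fb} extends to this space. For $r>0$ let $w=\int_0^re^{s\cS}V\,ds$. Then $V=e^{r\cS}V-\cS w$ and $\cE(w)\le r\|V\|^2$, whence
$$
\Big\|\int_0^tV(s/\eps)\,ds\Big\|\le t\,\|e^{r\cS}V\|+\sqrt{2tr\eps/\gamma}\;\|V\|\,.
$$
As $\|V\|$ is bounded and $\eps/\gamma\to0$, it suffices to show that $\limsup_{\eps\downarrow0}\|e^{r\cS}V\|\to0$ as $r\to\infty$.

In case (a), let $\pi_r$ be the transition function of the simple random walk. Then
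$$
e^{r\cS}V=\sum_yq(p_y)\sum_x\pi_r(x-y)f^\eps_x\tau_x\psi\,.
$$
The terms of the outer sum are orthogonal. So the norm converges, as $\eps\downarrow0$, to $\|f\|\,\|q(p_0)\|\,\|\sum_z\pi_r(z)\tau_z\psi\|$. This tends to zero as $r\to\infty$ by the mean ergodic theorem.

In case (b), for fixed $S$ the coefficients of $p_y^\alpha p_{y'}^{\alpha'}$ evolve by the symmetric transition function of two stirred particles. They are initially supported on $\{y'-y=z\}$. Schur's test gives $\|e^{r\cS}V\|^2\le c\,\varrho(2r)$, where $\varrho(r)$ is the probability that the relative position of the two particles, started at $z$, equals $z$ at time $r$. This position is an irreducible symmetric Markov chain on the infinite set $\Z^d\setminus\{0\}$, so $\varrho(r)\to0$. \qed

\medskip
For $\xi\in\cH$ let $\cP(\xi)=\sum_x\xi_x\cdot p_xS_x=\sum_x\la p_x,S_x\wedge\xi_x\ra$. Then
$$
\|\cP(\xi)\|^2=\beta^{-1}\|\xi\|^2\,,\qquad\cA F=\cP(\nabla F)\quad\mbox{for }F\in\cG\,.
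$$
The next lemma disposes of the fast part of the current in \eqref{eq:fast}.

\begin{lemma}\label{lem:vir}
If $f\in\cT_K$ is scalar and $v\in\fh$ is local and odd, then $\nabla^*[\wh fv]_\eps$ is negligible.
\end{lemma}

\Proof Let $\xi=[\wh fv]_\eps$ and $\psi=S_0\wedge v$. Let $X^\alpha_z$ be the derivative along $a_\alpha S_z$. We have $v=\sum_\alpha\psi^\alpha a_\alpha S_0$, and rotations are divergence free, so $\sum_\alpha X_0^\alpha\psi^\alpha={\rm div}_0\,v$. Also $\la\dot p_0,\psi\ra=-\beta^{-1}v\cdot\nabla_0U$. Therefore
$$
\cA\cP(\xi)=-\beta^{-1}\nabla^*\xi+\sum_{z,\alpha,\alpha'}\sum_xf^\eps_x\big(p_x^\alpha p^{\alpha'}_{x+z}-\beta^{-1}1_{z=0,\alpha=\alpha'}\big)\tau_x(X_z^{\alpha'}\psi^\alpha)\,,
$$
where $z$ ranges over a finite set.

The terms with $z\ne0$ are negligible by Lemma \ref{lem:avg}(b). The function $X_0^{\alpha'}\psi^\alpha$ is odd under $\iota$ and thus has mean zero. So the terms with $z=0$ are negligible by Lemma \ref{lem:avg}(a). Finally, \eqref{eq:fb} for $w=\eps\cP(\xi)$ at time $t/\eps$ shows that
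$$
\Big\|\int_0^t\cA\cP(\xi)(s/\eps)\,ds\Big\|=O(\eps+\sqrt{\eps\gamma}\,)\,.
$$
Hence $\cA\cP(\xi)$ is negligible as well. \qed

\medskip\noindent{\bf Proof of Theorem \ref{thm:main}:}
Let $f\in\cT_K$ be real and $\fg$-valued, and let $Z_t(f)$ be the value of $Z(f)$ at time $t/\eps$. We claim that, uniformly in $t\le t_0$,
\begin{equation}\label{eq:sys}
Y^\eps_t(f)\simeq Y^\eps_0(f)+\int_0^tZ_s(f)\,ds\,,\qquad Z_t(f)\simeq Z_0(f)-\int_0^tY^\eps_s(\Upsilon f)\,ds\,.
\end{equation}

For the first relation take $w=\sum_x\la f^\eps_x,p_x\ra$. By \eqref{eq:G} we have $\cA w=\eps J(f)$, and $\cE(w)=O(\eps^2)$. Thus \eqref{eq:fb} gives
$$
Y^\eps_t(f)-Y^\eps_0(f)=\int_0^tJ(f)(s/\eps)\,ds+O(\sqrt{\eps\gamma}\,)\quad\mbox{in }L^2.
$$
The function $\nabla^*[v\wh f\,]_\eps$ in \eqref{eq:fast} is a finite sum of terms covered by Lemma \ref{lem:vir}. As $\delta$ is arbitrary there, stationarity allows us to replace $J(f)$ by $Z(f)$.

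For the second relation, approximate $Z(f)$ in $\cD(\nabla)$ by elements of $\cG$, on which $\cE$ vanishes. This yields the exact identity
$$
Z_t(f)-Z_0(f)=\int_0^t\cP\big(\eps^{-1}\nabla Z(f)\big)(s/\eps)\,ds\,.
$$
By \eqref{eq:gradZ} we may replace $\eps^{-1}\nabla Z(f)$ by $-\beta^{-1}[\wt g\wh f\,]_\eps$. Next, for any $v\in L^2(B_K;\fh)$, with $g$ defined by $\wh g=X^*v$, the difference
$$
\cP([v]_\eps)-\sum_x\la p_x,g^\eps_x\ra
$$
is negligible. Indeed, its norm is at most $2\beta^{-1/2}\|v\|$, so it suffices to consider $v=\wh\varphi\,v_0$ with $\varphi\in\cT_K$ scalar and $v_0$ local. In that case the claim is Lemma \ref{lem:avg}(a) for the coordinates of $S_0\wedge v_0-\E[S_0\wedge v_0]$. Taking $v=\beta^{-1}\wt g\wh f$ and using \eqref{eq:ident} proves \eqref{eq:sys}.

The multipliers $\mathsf C_t=\cos(t\sqrt\Upsilon)$ and $\mathsf S_t=\sin(t\sqrt\Upsilon)/\sqrt\Upsilon$ are power series in $\Upsilon$. They preserve $\cT_K$, on which $\|\Upsilon\|\le K^2$. Iterating \eqref{eq:sys} $r$ times leaves a remainder of norm at most $\beta^{-1/2}\|f\|(Kt)^{2r}/(2r)!$. Letting $r\to\infty$ and using \eqref{eq:ZJ}, we get
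\begin{equation}\label{eq:sol}
Y^\eps_t(f)\simeq Y^\eps_0(\mathsf C_tf)+Z_0(\mathsf S_tf)\,.
\end{equation}

The two terms on the right are independent, the first being a function of the momenta and the second of the spins. Moreover $Y^\eps_t(f)$ and $Y_0^\eps(\mathsf C_tf)$ are exactly Gaussian, with variances $\beta^{-1}\|f\|^2$ and $\beta^{-1}\|\mathsf C_tf\|^2$. Dividing characteristic functions, we see that $Z_0(g)$, for $g=\mathsf S_tf$, is asymptotically centered Gaussian with variance
$$
\beta^{-1}\big(\|f\|^2-\|\mathsf C_tf\|^2\big)=\beta^{-1}\la g,\Upsilon g\ra\,.
$$
For $0<t<\pi/K$ the map $\mathsf S_t$ is a bijection of $\cT_K$, so this holds for every real $g\in\cT_K$.

By \eqref{eq:sol} and linearity, any finite sum $\sum_jY^\eps_{t_j}(f_j)$ with $f_j\in\cT_K$ is now asymptotically centered Gaussian, with variance
$$
\frac1\beta\Big\|\sum_j\mathsf C_{t_j}f_j\Big\|^2+\frac1\beta\Big\|\sqrt\Upsilon\sum_j\mathsf S_{t_j}f_j\Big\|^2=\frac1\beta\sum_{i,j}\la f_i,\mathsf C_{t_i-t_j}f_j\ra\,.
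$$
This extends to all Schwartz functions by density, since $\|Y^\eps_t(f)\|^2\to\beta^{-1}\|f\|^2$. The covariances converge because fourth moments are bounded. This proves \eqref{eq:cov}.

Finally, by \eqref{eq:ode} the expression in \eqref{eq:jos} equals $\int_0^tV(s/\eps)\,ds$ for $V=\sum_x\la p_x,(S_x-m)\wedge\varphi^\eps_x\ra$. This is negligible by Lemma \ref{lem:avg}(a). \qed

\section{The ordered and the Kosterlitz--Thouless phases}\label{sec:phases}

\noindent{\bf Proof of Corollary \ref{cor:main}(a),(b):}
The measure $\bar\mu$ is a translation invariant Gibbs measure, so almost all its ergodic components $\mu$ are Gibbs measures \cite[Chapter 14]{Ge}. It inherits two properties from the torus, where they hold in any constant field (see \cite{FSS} and \cite[Chapters 17 and 20]{Ge}). First, it is invariant and reflection positive for each reflection $\vartheta_i:x_i\mapsto1-x_i$. Second, it satisfies Gaussian domination: for finitely supported $g$,
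\begin{equation}\label{eq:GD}
\bar\mu(e^{F_g})\le e^{c_g}\,,\qquad F_g=\sum_x(\Delta g)_x\cdot S_x\,,\quad c_g=\frac1{2\beta}\sum_{\{x,y\}}|g_x-g_y|^2.
\end{equation}

A bounded translation invariant function agrees almost surely with a function of the spins in $\{x_i\ge1\}$. Let $F$ be such a function and $F'=F-F\circ\vartheta_i$, which is invariant too. Reflection positivity gives
$$
0\le\bar\mu(F'\cdot F'\circ\vartheta_i)=-\bar\mu(F'^2)\,,
$$
so $F=F\circ\vartheta_i$. Taking for $F$ the ergodic averages of local functions shows that almost every $\mu$ is invariant under each $\vartheta_i$, and hence under $\iota$.

Next apply \eqref{eq:GD} to the sum of $r$ translates of $g$, and average over all positions of these translates in a large box. The proportion of positions where two translates overlap or touch tends to zero. So the ergodic theorem gives
$$
\int\mu(e^{F_g})^r\,P(d\mu)\le e^{rc_g}\,,
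$$
where $P$ is the ergodic decomposition of $\bar\mu$. Letting $r\to\infty$, almost every $\mu$ satisfies \eqref{eq:GD} for all rational $g$, hence for all $g$. Expanding to second order in $g$ gives \eqref{eq:IR}.

Since $\bar\mu(S_0)\ne0$, we have $m\ne0$ with positive $P$-probability. On the $(n-1)$-dimensional space of the $a=m\wedge\nu$ with $\nu\perp m$, we have $|am|=|m||a|$. Part (a) now follows from Proposition \ref{prop:stiff} and the min--max principle.

For $n=2$, the measure $\bar\mu$ is the extremal Gibbs measure obtained from a constant boundary condition \cite{BFL,MMP}. It is therefore ergodic and invariant under all lattice symmetries. By \eqref{eq:stiff} the quadratic form $\Upsilon(k)$ has the same symmetries, so it equals $\rho_s|k|^2$. The bounds in (b) are those of Proposition \ref{prop:stiff}. \qed

\medskip
We turn to $d=n=2$, and write $S_x=(\cos\theta_x,\sin\theta_x)$. There is a unique translation invariant Gibbs measure $\mu$ \cite{BFL,MMP}. It thus satisfies Assumption \ref{ass}, and again $\Upsilon(k)=\rho_s|k|^2$.

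Let $\mu_\ell$ be the Gibbs measure on $[-\ell,\ell+1]^2$ with free boundary condition. Its dual is an integer valued height function $H$ on the faces, equal to zero on the outer face. The weight of $H$ is $\prod_e\mathsf w(r_e)$, where $r_e$ is the increment of $H$ across the edge $e$ and $e^{\beta\cos\theta}=\sum_r\mathsf w(r)e^{ir\theta}$. Let $o$ denote the central face.

We use two theorems of Lammers. By \cite{La1}, either $\Var H(o)$ is bounded in $\ell$, or it is at least $c\log\ell$ for all large $\ell$, with a universal $c>0$. By \cite{La2}, the first alternative implies exponential decay of $\E[S_0\cdot S_x]$. Corollary \ref{cor:main}(c) thus follows from the next proposition.

\begin{proposition}\label{prop:2d}
For $d=n=2$,
$$
\beta\rho_s\ge2\pi\limsup_{\ell\to\infty}\frac{\Var H(o)}{\log\ell}\,.
$$
\end{proposition}

\Proof Let $b$ be a real function on the edges $e=(x,x+e_i)$. Write $\theta_e=\theta_{x+e_i}-\theta_x$ and $I(b)=\beta\sum_eb_e\sin\theta_e$. By Fourier expansion, the partition function with weights $e^{\beta\cos(\theta_e+sb_e)}$ is proportional to the characteristic function of $\sum_eb_er_e$. Differentiating twice in $s$ gives the covariance duality (compare \cite{vEL})
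\begin{equation}\label{eq:dual}
\Var\Big(\sum_eb_er_e\Big)=\beta\sum_eb_e^2\,\mu_\ell(\cos\theta_e)-\mu_\ell\big(I(b)^2\big)\,.
\end{equation}

Take for $b$ the increments of the Green function of the dual graph, with pole at $o$ and value zero on the outer face. Then $\sum_eb_er_e=H(o)$. Let $b_x\in\R^2$ list the values of $b$ on the two edges issuing from $x$. Standard estimates \cite{LL} give $\sum_eb_e^2=(2\pi)^{-1}\log\ell+O(1)$, with only $O(1)$ coming from $|x|>\ell/2$. They also give
$$
|b_x|\le\frac c{1+|x|}\,,\qquad|b_x-b_y|\le\frac c{(1+|x|)^2}\qquad\mbox{for }|x|\le\ell/2,\ y\sim x\,.
$$

Fix $\delta>0$ and let $a$ be the rotation by $\pi/2$. The supremum in \eqref{eq:var} is the squared dual norm, with respect to $N$, of a functional that depends linearly on $k$. Approximating its Riesz representatives for $k=e_1,e_2$, we find real local fields $v(k)$, linear in $k$, with
$$
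2\E[v(k)\cdot\nabla_0I]-N(v(k))\ge\kappa(k)-(\beta\rho_s+\delta)|k|^2.
$$
Let $\xi_x=1_{|x|\le\ell/2}\,\tau_xv(b_x)$, and use
$$
\mu_\ell\big(I(b)^2\big)\ge2\mu_\ell\big(I(b)\nabla^*\xi\big)-\mu_\ell\big((\nabla^*\xi)^2\big)\,.
$$
After integration by parts, the right side is a quadratic form in $b$ of bounded range. Its coefficients are expectations of translates of finitely many local functions.

By Ginibre's monotonicity in the domain \cite{Gi}, the measures $\mu_\ell$ recentered at $x$ converge to $\mu$, uniformly in $|x|\le\ell/2$. Replacing $\mu_\ell$ by $\mu$ therefore costs $o(\log\ell)$. Replacing $b_y$ by $b_x$ for $y$ within bounded distance of $x$ costs $O(1)$. We obtain
$$
\mu_\ell\big(I(b)^2\big)\ge\sum_{|x|\le\ell/2}\big(\kappa(b_x)-(\beta\rho_s+\delta)|b_x|^2\big)-o(\log\ell)\,.
$$
The first term on the right of \eqref{eq:dual} is $\sum_{|x|\le\ell/2}\kappa(b_x)+o(\log\ell)$. Hence
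$$
\Var H(o)\le\frac{\beta\rho_s+\delta+o(1)}{2\pi}\log\ell\,,
$$
and $\delta$ is arbitrary. \qed

\section{The Langevin dynamics}\label{sec:lang}

We conclude with the dynamics generated by $\cL$ itself, which is Model A of \cite{HH2}. Here there is no conserved partner for the phase, and the transverse spin is expected to relax diffusively.

Fix a unit vector $\nu\perp m$ and let $F=\nu\cdot S_0$. Following the formula of Dembo and Deuschel \cite{DD} for the response to a Langevin perturbation, we define the transverse response function by
$$
R(x,t)=\la\nabla\tau_xF,\nabla e^{t\cL}F\ra=-\partial_t\,\E\big[\tau_xF\;e^{t\cL}F\big]\,.
$$
Let $\omega=\nabla F\in\fh$. By \eqref{eq:inter}, the Fourier transform of $R$ is $\wh R(k,t)=\la\omega,e^{-tT(k)}\omega\ra$.

\begin{theorem}\label{thm:lang}
Suppose that $\mu$ obeys the infrared bound and $m\ne0$. For each $k\ne0$ there is a measure $\sigma$ on $(0,1]$, depending only on $k/|k|$, such that for all $t>0$,
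$$
\lim_{\eps\downarrow0}\wh R(\eps k,t/\eps^2)=\int e^{-\beta|k|^2ts}\,\sigma(ds)\,.
$$
Its mass $\|\Pi\omega\|^2$ does not depend on $k$ and lies in $[\,|m|^2,1]$, while $\int s^{-1}\sigma(ds)\le1$. In particular, the limit differs from $e^{-\beta|k|^2t}$ by at most $1-|m|^2$.
\end{theorem}

\Proof Apply Proposition \ref{prop:abs} with $T_\eps=T(\eps k)$ and $g_\eps=\omega$, so that $h=0$ and $\wt g=\Pi\omega$. The operator $A=A(k)$ is quadratic in $k$, and \eqref{eq:Tk} gives $0\le A(k)\le\beta|k|^2$. Let $\sigma$ be the spectral measure of $A(k)/(\beta|k|^2)$ at $\Pi\omega$.

By \eqref{eq:a2}, the Stieltjes transforms of the spectral measures of $\eps^{-2}T(\eps k)$ at $\omega$ converge. Hence so do their integrals against continuous functions vanishing at infinity, which gives the stated limit.

For $F_b=\sum_xb_x\tau_xF$, the identity \eqref{eq:inter} gives $\la\nabla F_b,(\lambda+\bW)^{-1}\nabla F_b\ra\le\|F_b\|^2$. Taking $b=\Delta g$ and using \eqref{eq:IR}, we get
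$$
\la\omega,(\lambda+T(k))^{-1}\omega\ra\le\Big(\beta\sum_i|1-e^{ik_i}|^2\Big)^{-1}.
$$
Replace $(k,\lambda)$ by $(\eps k,\eps^2\lambda)$, multiply by $\eps^2$, and let $\eps\downarrow0$ and then $\lambda\downarrow0$. This yields $\int s^{-1}\sigma(ds)\le1$. In particular $\sigma$ has no atom at zero.

For the mass, let $a=m\wedge\nu/|m|$, so that $\la Xa,\omega\ra=|m|$ and $\|Xa\|\le1$. Take $b=f^\eps$ with $f\in\cT_K$ scalar. By the spectral theorem,
$$
\big\|F_b-\lambda(\lambda-\eps^{-2}\cL)^{-1}F_b\big\|\le\eps^{-1}\lambda^{-1/2}\|\nabla F_b\|\,.
$$
Pair this difference with $\nabla^*[\wh f\,Xa]_\eps$, whose norm is $O(\eps)$ by \eqref{eq:ward}. Using \eqref{eq:inter} and \eqref{eq:a1}, we obtain
$$
\int\big\la Xa,\omega-\lambda(\lambda+A(k))^{-1}\Pi\omega\big\ra|\wh f|^2dk=O(\lambda^{-1/2})\,.
$$
Letting $\lambda\to\infty$ gives $\la Xa,\Pi\omega\ra=|m|$. Hence $|m|\le\|\Pi\omega\|\le\|\omega\|\le1$.

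The last assertion follows from the bound on the mass, from $\int(s^{-1}-1)\,\sigma(ds)\le1-|m|^2$, and from $0\le e^{-rs}-e^{-r}\le s^{-1}-1$ for $r\ge0$ and $s\in(0,1]$. \qed

\begin{thebibliography}{99}

\bibitem{AKR} S. Albeverio, Yu. G. Kondratiev and M. R\"ockner, Uniqueness of the stochastic dynamics for continuous spin systems on a lattice. {\em J. Funct. Anal.} {\bf 133} (1995).

\bibitem{BBO} G. Basile, C. Bernardin and S. Olla, Momentum conserving model with anomalous thermal conductivity in low dimensional systems. {\em Phys. Rev. Lett.} {\bf 96} (2006).

\bibitem{BS} M. Sh. Birman and T. A. Suslina, Second order periodic differential operators. Threshold properties and homogenization. {\em St. Petersburg Math. J.} {\bf 15} (2004).

\bibitem{BO} N. Braxmeier-Even and S. Olla, Hydrodynamic limit for a Hamiltonian system with boundary conditions and conservative noise. {\em Arch. Ration. Mech. Anal.} {\bf 213} (2014).

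\bibitem{BFL} J. Bricmont, J.-R. Fontaine and L. J. Landau, On the uniqueness of the equilibrium state for plane rotators. {\em Comm. Math. Phys.} {\bf 56} (1977).

\bibitem{DD} A. Dembo and J.-D. Deuschel, Markovian perturbation, response and fluctuation dissipation theorem. {\em Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 46} (2010).

\bibitem{Do} B. Doyon, Hydrodynamic projections and the emergence of linearised Euler equations in one-dimensional isolated systems. {\em Comm. Math. Phys.} {\bf 391} (2022).

\bibitem{vEL} D. van Engelenburg and M. Lis, On the duality between height functions and continuous spin models. arXiv:2303.08596.

\bibitem{FBJ} M. E. Fisher, M. N. Barber and D. Jasnow, Helicity modulus, superfluidity, and scaling in isotropic systems. {\em Phys. Rev. A} {\bf 8} (1973).

\bibitem{FSS} J. Fr\"ohlich, B. Simon and T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking. {\em Comm. Math. Phys.} {\bf 50} (1976).

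\bibitem{FS} J. Fr\"ohlich and T. Spencer, The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas. {\em Comm. Math. Phys.} {\bf 81} (1981).

\bibitem{GKMMN} Y. Gao, K. Kirkpatrick, J. Marzuola, J. Mattingly and K. Newhall, Limiting behaviors of high dimensional stochastic spin ensembles. {\em Commun. Math. Sci.} {\bf 19} (2021).

\bibitem{Ge} H.-O. Georgii, {\em Gibbs Measures and Phase Transitions}, 2nd ed. De Gruyter, 2011.

\bibitem{GOS} G. Giacomin, S. Olla and H. Spohn, Equilibrium fluctuations for $\nabla\varphi$ interface model. {\em Ann. Probab.} {\bf 29} (2001).

\bibitem{Gi} J. Ginibre, General formulation of Griffiths' inequalities. {\em Comm. Math. Phys.} {\bf 16} (1970).

\bibitem{HH} B. I. Halperin and P. C. Hohenberg, Hydrodynamic theory of spin waves. {\em Phys. Rev.} {\bf 188} (1969).

\bibitem{HeS} B. Helffer and J. Sj\"ostrand, On the correlation for Kac-like models in the convex case. {\em J. Statist. Phys.} {\bf 74} (1994).

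\bibitem{HH2} P. C. Hohenberg and B. I. Halperin, Theory of dynamic critical phenomena. {\em Rev. Mod. Phys.} {\bf 49} (1977).

\bibitem{HoS} R. Holley and D. Stroock, Diffusions on an infinite dimensional torus. {\em J. Funct. Anal.} {\bf 42} (1981).

\bibitem{La1} P. Lammers, A dichotomy theory for the height functions of the BKT transition. arXiv:2211.14365.

\bibitem{La2} P. Lammers, Bijecting the BKT transition. arXiv:2301.06905.

\bibitem{LL} G. F. Lawler and V. Limic, {\em Random Walk: A Modern Introduction}. Cambridge University Press, 2010.

\bibitem{LZ} T. J. Lyons and W. A. Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result. {\em Ast\'erisque} {\bf 157--158} (1988).

\bibitem{Me} N. D. Mermin, Absence of ordering in certain classical systems. {\em J. Math. Phys.} {\bf 8} (1967).

\bibitem{MMP} A. Messager, S. Miracle-Sol\'e and C. Pfister, Correlation inequalities and uniqueness of the equilibrium state for the plane rotator ferromagnetic model. {\em Comm. Math. Phys.} {\bf 58} (1978).

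\bibitem{NS} A. Naddaf and T. Spencer, On homogenization and scaling limit of some gradient perturbations of a massless free field. {\em Comm. Math. Phys.} {\bf 183} (1997).

\bibitem{OVY} S. Olla, S. R. S. Varadhan and H.-T. Yau, Hydrodynamical limit for a Hamiltonian system with weak noise. {\em Comm. Math. Phys.} {\bf 155} (1993).

\bibitem{OX} S. Olla and L. Xu, Equilibrium fluctuation for an anharmonic chain with boundary conditions in the Euler scaling limit. {\em Nonlinearity} {\bf 33} (2020).

\bibitem{SSS} L. Sasv\'ari, F. Schwabl and P. Sz\'epfalusy, Hydrodynamics of an $n$-component phonon system. {\em Physica A} {\bf 81} (1975).

\bibitem{Sp} H. Spohn, Fluctuating hydrodynamics for a chain of nonlinearly coupled rotators. arXiv:1411.3907.

\end{thebibliography}

\end{document}
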